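\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{hyp}{Hypothesis A}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}\newcommand{\OO}{\mathbb O}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\fq}{\mathfrak q}\newcommand{\fe}{\mathfrak e}\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}\newcommand{\fn}{\mathfrak n}
\newcommand{\bd}{\mathbf d}\newcommand{\bM}{\mathbf M}
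\newcommand{\Sb}{\overline\Sigma}\newcommand{\hl}{\widehat\lambda}
\newcommand{\ot}{\otimes}\newcommand{\bs}{\backslash}\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ch}{char}

\title[Theta classes and the anticyclotomic main conjecture]{Theta classes on Shimura curves and the anticyclotomic main conjecture for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Euler system divisibility in the main conjecture for the Bertolini--Darmon--Prasanna--Hsieh $p$-adic $L$-function of a Hilbert modular form of parallel weight two over a totally real field of degree at least two. We assume that the Galois representation has large image and, in odd degree, that the form is special at a non-split prime. The form may have any type of reduction at $p$. We deduce that the Selmer group is cotorsion with vanishing $\mu$-invariant under suitable local hypotheses, and we bound ranks of elliptic curves. The proof uses cup products of CM classes on unitary Shimura curves and a patching argument with tame anticyclotomic characters.
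\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
This article has two aims: (i) to construct Galois cohomology classes for a Hilbert modular form twisted by anticyclotomic characters whose weight is large at every infinite place, and (ii) to deduce from them one divisibility in the main conjecture formulated by Hsieh in \cite{Hs}.

Let $F$ be a totally real field of degree $d\ge2$ with adele ring $\A$. Let $E/F$ be a CM extension with complex conjugation $c$. Fix a prime $p\ge5$, an identification $\C\simeq\C_p$ and a CM type $\Sigma$ of $E$. Write $\Sigma_p$ and $\Sb_p$ for the sets of $p$-adic places induced by $\Sigma$ and by its conjugate. We suppose that
\begin{equation}\label{ord}\tag{ord}\Sigma_p\cap\Sb_p=\emptyset.\end{equation}
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\A)$ of parallel weight two. Let $\fn^-$ be the part of its conductor supported at primes that do not split in $E$. Let $\lambda$ be a Hecke character of $E$, trivial on $\A^\times$, with $\lambda_\sigma(z)=z/\bar z$ for $\sigma\in\Sigma$. As in \cite{Hs}, we suppose that
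\begin{equation}\label{sf}\tag{sf}\fn^-\text{ is square-free, and }\epsilon(\half,\pi_{E_v}\ot\lambda_v)=+1\text{ for }v\mid\fn^-.\end{equation}
Let $\Gamma\simeq\Z_p^d$ be the Galois group of the anticyclotomic extension of $E$, and let $\OO$ be the ring of integers of $\C_p$. Generalizing \cite{BDP}, Hsieh constructed from CM values of Hilbert modular forms an element
\[\cL=\cL_\Sigma(\pi,\lambda)\in\OO[[\Gamma]].\]
It interpolates $L(\half,\pi_E\ot\lambda\phi)$ for the characters $\phi$ of $\Gamma$ of infinity type $(m,-m)$ with $m\ge0$.

Let $\cO\subset\OO$ be the ring of integers of a large finite extension of $\Q_p$. Let $\rho:G_F\to\GL(T)=\GL_2(\cO)$ be the Galois representation of $\pi$, normalized so that $\det\rho$ is the cyclotomic character $\varepsilon$. Let $\hl$ be the $p$-adic avatar of $\lambda$, put $\Lambda=\cO[[\Gamma]]$, and let $\Psi:G_E\to\Lambda^\times$ be the tautological character. With $M=T\ot\hl\Psi$, and with $\vee$ denoting the Pontryagin dual, set
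\[\Sel_\Sigma(\pi,\lambda)=\ker\Big\{H^1(E,M\ot_\Lambda\Lambda^\vee)\to\prod_{w\notin\Sigma_p}H^1(I_w,M\ot_\Lambda\Lambda^\vee)\Big\}.\]
We take the characteristic ideal of a non-torsion module to be zero.

\begin{conj}[\cite{Hs}] The ideal $\ch_\Lambda\Sel_\Sigma(\pi,\lambda)^\vee\cdot\OO[[\Gamma]]$ is generated by $\cL$.\end{conj}

We work under the following hypothesis. By Serre's theorem it holds for all but finitely many $p$ when $\pi$ comes from an elliptic curve without complex multiplication.

\begin{hyp} The group $\rho(G_E)$ contains $\SL_2(\Z_p)$. There is $g_1\in G_F\smallsetminus G_E$ such that $\rho(g_1)$ has eigenvalues $1$ and $\varepsilon(g_1)$, with $\varepsilon(g_1)\not\equiv\pm1\pmod p$.\end{hyp}

\begin{thmA}\label{A} Assume \eqref{ord}, \eqref{sf} and Hypothesis A. If $d$ is odd, assume also that $\fn^-\ne(1)$. Then
\[\cL\in\ch_\Lambda\Sel_\Sigma(\pi,\lambda)^\vee\cdot\OO[[\Gamma]][1/p].\]
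This holds without inverting $p$ if, in addition,
\begin{equation}\label{loc}\tag{loc}
H^0(E_v,T/\fm_\cO T\ot\hl)=0\text{ at each non-split }v\text{ where }T\ot\hl\text{ is ramified.}
\end{equation}
\end{thmA}

There is no condition on $\pi$ or $\lambda$ at $p$, and $p$ may ramify in $F$. Condition \eqref{loc} is empty when the conductors of $\pi$ and $\lambda$ are products of split primes. We do not prove the opposite divisibility, and we do not treat other weights or central characters.

For $F=\Q$ the conjecture is known in many cases. Upper bounds for the Selmer group come from Heegner points \cite{Ho,CH} and lower bounds from Eisenstein congruences; see \cite{CLW,BCS,LPV}. For $F\neq\Q$, the results of \cite{Lo,VO,Wn1,Fo,Wan} concern the ordinary Selmer group, which governs twists of finite order. The $p$-adic $L$-function related to CM points on a Shimura curve \cite{LZZ} interpolates characters whose weight is large at one infinite place, whereas $\cL$ requires this at all $d$ of them. To our knowledge, neither divisibility was known for $d\ge2$ and $\pi$ without complex multiplication.

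Combining Theorem \ref{A} with Hsieh's theorem on the analytic $\mu$-invariant gives its algebraic counterpart.

\begin{thmA}\label{B} Keep the assumptions of the first part of Theorem \ref{A}. Suppose that $p$ is unramified in $F$, and that $\lambda(\cO_{E_v}^\times)$ has order prime to $p$ for every non-split finite place $v$. Then $\Sel_\Sigma(\pi,\lambda)$ is $\Lambda$-cotorsion. If \eqref{loc} holds, its $\mu$-invariant is zero.\end{thmA}

The next result concerns a point outside the range of interpolation. For $F=\Q$, by the formula of \cite{BDP}, the analogue of its last assertion is Kolyvagin's bound on the rank.

\begin{thmA}\label{C} Keep the assumptions of the first part of Theorem \ref{A}. Suppose that $\pi$ is attached to an elliptic curve $\mathcal E/F$ and that $\hl$ factors through $\Gamma$. Then the order of vanishing of $\cL$ at the character $\hl^{-1}$ is at least $\operatorname{corank}\Sel_{p^\infty}(\mathcal E/E)-d$. In particular, if $\cL(\hl^{-1})\ne0$, then $\operatorname{rank}\mathcal E(E)\le d$.\end{thmA}

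The proof of Theorem \ref{A} has three steps.
\begin{enumerate}
\item We pair $\pi$ with a product of two theta functions on a \emph{definite} unitary group in two variables. These theta periods are $p$-adic measures, and the Rallis inner product formula expresses $\cL$ quadratically in them.
\item At a level raising prime $\fq$ we make both theta functions supercuspidal. They then define classes in $H^1$ of a unitary Shimura curve, carried by Deligne--Lusztig curves in the fibre at $\fq$. Their cup product is a Galois cohomology class whose residue at $\fq$ is a theta period. Hence the periods annihilate the Selmer group, up to an error in $\Lambda$.
\item We adjoin variables coming from tame anticyclotomic characters, and patch. For a good choice of the characters, the dual Selmer group needs only two generators at each divisor, and no divisor in its support is pulled back from $\Lambda$. Annihilation then becomes divisibility, and the errors disappear.
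\end{enumerate}

The closest earlier work is that of Castella and Do \cite{CD}. Over $\Q$ they use diagonal cycles with two CM factors, together with a $p$-adic reciprocity law for ordinary forms, and they propose totally real fields as future work. Our classes are of the same nature. They are also modelled on Kato's elements \cite{Ka}, with the CM classes studied in \cite{Li2} in place of Siegel units. The use of level raising follows Bertolini--Darmon \cite{BD} and Nekov\'a\v r \cite{N2}; for diagonal cycles compare \cite{Wn2}. The theta correspondence in (1) was studied by Harris \cite{Ha}, and our integrality lemma follows ideas of \cite{Fi,BK}; see also \cite{Le}. Step (3) combines the pairings of Mazur--Tate \cite{MT} with Taylor--Wiles patching. Other uses of patching in Iwasawa theory are in \cite{Sw,KN}.

Section \ref{S1} sets up the Selmer complexes. Theta periods are defined in \S\ref{S2} and compared with $\cL$ in \S\ref{S3}. The classes are constructed in \S\ref{S4} and applied in \S\ref{S5}. The theorems are proved in \S\ref{S6}.

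\section{Notation and definitions}\label{S1}
\subsection{Conventions}
The assumptions of the first part of Theorem \ref{A} are in force throughout. We write $\psi$ for the standard character of $\A/F$, $q_v$ for the norm of $v$, and $a_v$ for the eigenvalue of $T_v$ on $\pi$. The representation $\pi$ is tempered and $T$ is pure of weight $-1$ \cite{Bl}. Reciprocity maps are geometrically normalized. On an open subgroup of the inertia group at $w$, the character $\hl$ equals $\varepsilon$ if $w\in\Sigma_p$ and $\varepsilon^{-1}$ if $w\in\Sb_p$. Correspondingly, for $a\in E_w^\times$,
\begin{equation}\label{unit}
\lambda_w(a)|a|_w^{-1}\in\OO^\times\quad(w\in\Sigma_p),\qquad \lambda_w(a)|a|_w\in\OO^\times\quad(w\in\Sb_p).
\end{equation}
The Weil pairing $\langle\,,\rangle$ on $T$ identifies the conjugate $M^c=T\ot(\hl\Psi)^{-1}$ with $\Hom_\Lambda(M,\Lambda(1))$. Since $\SL_2(\Z_p)$ is perfect, we can fix $g_0$ in the second derived subgroup of $G_E$ with $\rho(g_0)=-1$.

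For a complete Noetherian local $\cO$-algebra $R$ with finite residue field, put $R_\OO=R\widehat\ot_\cO\OO$. A \emph{functional} is an $\cO$-linear map $t:\OO\to\cO$; it induces a map $R_\OO\to R$. The module $\OO$ has an orthonormal basis over $\cO$. So by the Artin--Rees lemma, for an ideal $I\subset R$,
\begin{equation}\label{fun}x\in IR_\OO\iff t(x)\in I\text{ for all functionals }t.\end{equation}

Let $S$ be a finite set of finite places of $F$. It contains the places above $2p$ and those where $E/\Q$, $\pi$ or $\lambda$ is ramified, and the ring of $S$-integers of $E$ has class number prime to $p$. We shall enlarge $S$ finitely many times, in particular so that all fixed data are unramified outside $S$. Let $G_S$ be the Galois group of the maximal extension of $E$ unramified outside $S$.

\begin{defn}\label{aux} An \emph{auxiliary set} of depth $n$ is a finite set $Q$ of split places $v=w\bar w\notin S$. Each comes with a choice of $w$ and a homomorphism $\eta_v:G_E\to\Z/p^n$, subject to the following conditions.
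\begin{enumerate}
\item We have $\eta_v^c=-\eta_v$. The character $\eta_v$ is totally ramified at $w$, unramified outside $v$, and trivial on the decomposition groups above $S$.
\item Modulo $\fm_\cO$ we have $\rho(\Frob_w)\equiv-1$ and $\hl(\Frob_w)\equiv1$.
\end{enumerate}
\end{defn}
Put $\Gamma_Q=\Gamma\times(\Z/p^n)^Q$ and $R_Q=\cO[[\Gamma_Q]]$. Let $\Psi_Q:G_E\to R_Q^\times$ be given by $\Psi$ and the $\eta_v$, and put $M_Q=T\ot\hl\Psi_Q$. By (2) and local duality, $M_Q$ has no Galois cohomology at the places above $Q$.

\subsection{The $p$-adic $L$-function}
For a split place $w$ above $v$ and a Hecke character $\chi$ of $E$, put
\[e_w(\chi)=\epsilon(\half,\pi_v\ot\chi_w,\psi_v)\,L(\half,\pi_v\ot\chi_w)^{-2}.\]
We use \cite[Thm.~A]{Hs} only in the following form. It is the case $m=0$, with the $p$-adic units and the group-like factors collected in $u_\eta$. We let $S$ contain the primes dividing the polarization ideal chosen there.

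\begin{thm}[Hsieh]\label{hsieh} There is $\Omega\in\C^\times$ with the following property. For every auxiliary set $Q$ and every character $\eta$ of $(\Z/p^n)^Q$, there is $u_\eta\in\Lambda_\OO^\times$ such that the element $\cL_\Sigma(\pi,\lambda\eta)\in\Lambda_\OO$ satisfies
\[\phi\big(u_\eta\cL_\Sigma(\pi,\lambda\eta)\big)=\Omega^{-1}L(\half,\pi_E\ot\lambda\eta\phi)\prod_{w\in\Sb_p}e_w(\lambda\eta\phi)\]
for all characters $\phi$ of $\Gamma$ of finite order.
\end{thm}

\subsection{Selmer complexes}
\begin{lm}\label{local}
\begin{enumerate}
\item The image in $\Gamma$ of $G_{E_w}$ has rank at least two if $w\mid p$, and is infinite if $w$ is split.
\item If $w\mid p$, the $G_{E_w}$-coinvariants of any Tate twist of $M$ or $M^c$ are pseudo-null. If $w\nmid p$, the cohomology of $R\Gamma(E_w,M)$ is $\Lambda$-torsion.
\item The kernel of $\rho|_{G_E}$ has open image in $\Gamma$.
\end{enumerate}
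\end{lm}
\begin{proof}
(1) The space $\Gamma\ot\Q$ is the direct sum of the inertia groups at the places $w'\in\Sigma_p$, of dimensions $[E_{w'}:\Q_p]$. Let $w$ be split and let $\alpha$ generate a power of $w$. Then $\alpha/\bar\alpha$ is not a root of unity. By the product formula, the image of $G_{E_w}$ contains an element with non-zero component at every $w'\ne w,\bar w$. As $d\ge2$, this gives (1).

(2) The element $\det(1-g\,|\,M)$ is a polynomial in $\Psi(g)$ with unit leading coefficient. Two such polynomials in independent elements of $\Gamma$ are coprime. With (1), this proves the first claim. At a split $w\nmid p$ these polynomials show that $H^0$ and $H^2$ are torsion, and at a non-split $w$ purity shows it. The local Euler characteristic is zero, so $H^1$ is torsion too.

(3) The Lie algebra of $\rho(G_E)$ is reductive and its centre consists of scalars. So $c$ acts trivially on its abelianization, whereas $c$ acts on $\Gamma$ by $-1$.
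\end{proof}

Let $C_Q$ be Nekov\'a\v r's Selmer complex \cite{N1} of $M_Q$ over $G_{S\cup Q}$ with the following local conditions. There is no condition at $\Sigma_p$ or above $Q$. The condition at $\Sb_p$ is zero. At $w\nmid p$ above $S$ it is the unramified condition
\[U_w^+=\big[(T\ot\hl)^{I_w}\ot\Psi_Q\xrightarrow{\Frob_w-1}(T\ot\hl)^{I_w}\ot\Psi_Q\big].\]
Enlarging $S$ does not change $C_Q$. Put $C=C_\emptyset$. Call a height one prime $P$ of $\Lambda$ \emph{good} if $p\notin P$ or if \eqref{loc} holds.

\begin{lm}\label{complex}
\begin{enumerate}
\item The complex $C_Q$ is represented by a square matrix over $R_Q$, placed in degrees $1$ and $2$. We have $C_Q\ot^L_{R_Q}\Lambda\simeq C$.
\item Let $\bM$ be a minimal such matrix for $C$ and put $D=\det\bM$. Then $D\in\ch_\Lambda\Sel_\Sigma(\pi,\lambda)^\vee$.
\item Suppose that $D\ne0$, and let $P$ be good with residue field $K$. Then $H^1(C\ot K)$ has even dimension, and it injects into $H^1(G_S,M/PM)\ot K$.
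\end{enumerate}
\end{lm}
\begin{proof}
(1) The complex is perfect and commutes with base change. The residual representation is irreducible, so the residual complex has no $H^0$ or $H^3$. The global term has Euler characteristic $-2d$, and so does the sum of the local terms at $\Sb_p$. Hence $C_Q$ has Euler characteristic zero. The last claim holds because the local terms at $Q$ are acyclic.

(2) Conjugation by $c$ identifies $\Sel_\Sigma(\pi,\lambda)$ with the group of classes in $H^1(G_S,M^\vee(1))$ that are unramified outside $\Sb_p$. By Poitou--Tate duality, those that are moreover trivial at $\Sigma_p$ lie in the image of $H^2(C)^\vee$. The dual of $H^1_{\rm ur}(E_w,M^\vee(1))$ is the kernel of $\Frob_w-1$ on $M(-1)_{I_w}$. Its support lies in that of the cokernel, so it is pseudo-null for $w\mid p$ by Lemma \ref{local}.

(3) Localize at $P$ and let $w\nmid p$. If $p\notin P$, or if $T\ot\hl$ is unramified at $w$, then $U_w^+$ is the usual unramified condition. Otherwise $U_w^+$ and $R\Gamma(E_w,M)$ are both acyclic, by Lemma \ref{local}(1) if $w$ is split and by \eqref{loc} if not. Also $H^0(E_w,M\ot K)=0$ for $w\mid p$, by Lemma \ref{local}(2). This gives the injectivity.

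By Shapiro's lemma, $C$ is a Selmer complex over $F$ for $\operatorname{Ind}_E^FM$. This module has a perfect skew-symmetric $\Lambda$-bilinear pairing to $\Lambda(1)$. By the above, the local conditions are their own orthogonal complements at $P$. In this situation the generalized Cassels--Tate pairing on the torsion module $H^2(C)_P$ is non-degenerate and skew-symmetric \cite[Ch.~10]{N1}. As $p$ is odd, $H^2(C)_P$ is a direct sum of two isomorphic modules. Its minimal number of generators is $\dim H^1(C\ot K)$.
\end{proof}

Theorem \ref{A} is empty if $\cL=0$. \emph{From now on we assume that $\cL\ne0$.}

\section{Theta periods}\label{S2}
\subsection{The unitary group}
Let $B$ be a totally definite quaternion algebra over $F$. We take it split at all finite places if $d$ is even, and ramified at exactly one finite place, dividing $\fn^-$, if $d$ is odd. Then $E$ embeds in $B$, and $\pi$ transfers to a space $\pi^B$ of functions on $B^\times\bs B_f^\times/\A_f^\times$. View $V=B$ as a right $E$-vector space, with the Hermitian form $(x,x)=\Nrd(x)$. Then
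\[G:=\mathrm U(V)=\widetilde G/\mathbf G_m,\qquad \widetilde G=\{(b,e)\in B^\times\times E^\times:\Nrd b=e\bar e\},\]
where $(b,e)$ acts by $x\mapsto bxe^{-1}$.

For $g=(b,e)\in G(\A)$ let $[g]\in\Gamma_Q$ be the image of $\rec(e)^{-1}$. A character $\phi$ of $\Gamma_Q$ of finite order gives the automorphic character $\phi([g])$ of $G$, again written $\phi$. It is trivial at the non-split places. At a split place it equals $\phi_w(\det g)$ on $G_v=\GL_2(E_w)$. We regard elements of $\pi^B$ as functions on $G(\A)$, and fix an irreducible constituent $\varsigma$ of the resulting space. It is trivial at infinity, and $\varsigma_v=\pi_v$ at split places.

\subsection{Weil representations}
Fix Hecke characters $\mu_1,\mu_2$ of $E$ that restrict to the quadratic character $\tau_{E/F}$ on $\A^\times$. We require $\mu_1\mu_2=\lambda$ and $\mu_{i,\sigma}(z)=z/|z|$ for $\sigma\in\Sigma$.

Let $W=W_1\oplus W_2$ be a sum of skew-Hermitian lines. Put $H=\mathrm U(W)$ and $\mathbb W=V\ot_EW$. Let $\omega_i$ be the Weil representation of $G(\A)$ attached to $W_i$, $\psi$ and $\mu_i$ \cite{HKS}. Then $\omega=\omega_1\ot\omega_2$ is a representation of $G(\A)\times G(\A)$. Its restriction to the diagonal is the Weil representation attached to $W$ and $\lambda$, and it commutes with an action of $H(\A)$. With $\Theta$ the theta distribution, put
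\[\theta_\Phi(g_1,g_2)=\Theta(\omega(g_1,g_2)\Phi),\qquad \theta_\Phi(f)(h)=\int_{[G]}\theta_{\omega(h)\Phi}(g,g)f(g)\,dg,\]
where $[G]=G(F)\bs G(\A)$.

At a split place $v$, the space $\mathbb W_v$ is the sum of two Lagrangians indexed by the places $w\mid v$. For either $w$, the representation $\omega_v$ has a model on $\cS(M_2(E_w))$. The $i$-th row corresponds to $W_i$, and
\begin{equation}\label{split}\omega_i(g)\varphi(x)=\mu_{i,w}(\det g)|\det g|^{1/2}\varphi(xg).\end{equation}
The group $H_v$ acts by left multiplication, twisted by a character of the determinant.

At an infinite place, $G_\sigma$ fixes the Gaussian of $\omega_i$ for exactly one of the two signs of $W_{i,\sigma}$. We give both lines this sign. We choose the splitting over $H$ so that $H_\sigma$ also fixes the Gaussian. The infinite component of every $\Phi$ will be the Gaussian.

\subsection{The inner product formula}
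For factorizable $f_1,f_2\in\varsigma$ and $\Phi_1,\Phi_2$, put
\[Z_v(\phi)=\frac{\zeta_v(2)L(1,\tau_{E_v/F_v})}{L(\half,\pi_{E_v}\ot\lambda_v\phi_v)}\int_{G_v}\langle\omega(g)\Phi_{1,v},\Phi_{2,v}\rangle\langle\varsigma(g)f_{1,v},f_{2,v}\rangle\phi(g)\,dg.\]
This converges absolutely, and it equals $1$ for unramified data. The Rallis inner product formula \cite{Ic,Ya} states that
\begin{equation}\label{rallis}
\int_{[H]}\theta_{\Phi_1}(f_1\phi)\overline{\theta_{\Phi_2}(f_2\phi)}\,dh=c_0\,L(\half,\pi_E\ot\lambda\phi)\prod_{v<\infty}Z_v(\phi),
\end{equation}
where $c_0\ne0$ is independent of $\phi$ and of the data.

At a split place put $\chi=\lambda_w\phi_w$, and let
\[I(\Phi,\chi)=\int_{\GL_2(E_w)}\Phi(x)\chi(\det x)|\det x|\,\pi_v(x)\,d^\times x\]
be the Godement--Jacquet operator. Substituting $g=x^{-1}y$ in the definition gives
\begin{equation}\label{GJ}
Z_v(\phi)=\Big(\frac{I(\Phi_1,\chi)f_1}{L(\half,\pi_v\ot\chi)},\ \frac{I(\overline{\Phi_2},\chi^{-1})\overline{f_2}}{L(\half,\pi_v\ot\chi^{-1})}\Big).
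\end{equation}
Here $(\,,)$ is the invariant bilinear pairing, and we omit a positive constant which is $1$ for $v\notin S$.

Suppose that $\phi_w$ is unramified. By \cite{GJ}, both entries of \eqref{GJ} are Laurent polynomials in $\phi_w(\varpi_w)$. At each value of $\phi_w(\varpi_w)$ in $\C^\times$ they are non-zero equivariant maps, so they are surjective. Hence \emph{the $Z_v$, for varying data, are Laurent polynomials without a common zero.}

We now choose $W$. At a non-split finite place, $Z_v$ does not depend on $\phi$. It is non-zero for some plane $W_v$ and some data. Indeed, the doubling zeta integral is a non-zero functional on the degenerate principal series of $\mathrm U(2,2)$, and the latter is spanned by the Siegel--Weil sections of the two planes \cite{KS}. Choose such planes, split at almost all places.

Suppose that they, together with the planes prescribed at infinity, did not come from a global $W$. Then the corresponding Siegel Eisenstein series would vanish at the centre \cite[\S2]{Li1}. By the doubling identity, the right side of \eqref{rallis} would be zero for all $\phi$. This contradicts $\cL\neq0$. So they come from a global plane $W$, which we fix.

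\subsection{Integrality}
For $v\nmid p$, let $\cS_v\subset\omega_v$ be the lattice of $\OO$-valued functions in a Schr\"odinger model. Up to a scalar, it is the only lattice stable under the Heisenberg group. For $v\notin S$ we normalize it to be generated by the spherical vector. It is stable under $G_v\times G_v$. At a split place this follows from \eqref{split}. At a non-split place it holds because $G_v$ is generated by compact subgroups.

For $v\mid p$ we use the model \eqref{split} with $w\in\Sb_p$, and put $\cS_v=\cS(M_2(E_w),\OO)$. This is also stable, by the analogue of \eqref{unit} for $\mu_i$. Let $\cS=\bigotimes_v\cS_v$.

\begin{lm}\label{integral} The distribution $\Theta$ is $p$-adically bounded on $\cS$.\end{lm}
\begin{proof}
Choose an $\cO_E$-lattice $\mathbb L\subset\mathbb W$ on which the trace to $\Q$ of the symplectic form takes even values. Give $\mathbb W_\infty$ the complex structure defined by the Gaussian. Then $A=\mathbb W_\infty/\mathbb L$ is an abelian variety with a symmetric ample line bundle $\mathcal N$. Our choices are the same at all $\sigma\in\Sigma$, so $A$ is isogenous to a power of a CM abelian variety of type $\Sigma$ or $\Sb$.

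The theory of theta functions \cite{Mu} identifies the finite part of $\omega$ with $\varinjlim_nH^0(A,n^*\mathcal N)$. The Heisenberg group acts through the theta groups, and $\Theta$ is a multiple of evaluation at the origin. Extend $(A,\mathcal N)$ to an abelian scheme $\mathcal A$ over $\OO$ with a rigidified line bundle, and put $\mathcal H=\varinjlim_nH^0(\mathcal A,n^*\mathcal N)$. The distribution $\Theta$ is bounded on $\mathcal H$. The theta group schemes act on $\mathcal H$, so $\mathcal H$ is stable under the Heisenberg group.

By \eqref{ord}, $\mathcal A$ is ordinary. The multiplicative part of $\mathcal A[p^\infty]$ corresponds to the Lagrangian $\mathbb W\ot E_{\Sigma_p}$ or to $\mathbb W\ot E_{\Sb_p}$. The multiplicative part of $\mathcal A[p^{2m}]$ is isotropic, so it lifts to a diagonalizable subgroup scheme of the theta group of $(p^m)^*\mathcal N$. Its isotypic projectors therefore preserve the integral sections. In the model where this Lagrangian acts by multiplication by characters, the projectors are multiplication by characteristic functions of arbitrarily small cosets.

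Start from a multiple of the characteristic function of a lattice that lies in $\mathcal H$. Applying projectors and Heisenberg operators, we find that $\Theta$ is bounded on $\cS$ or on the analogous lattice $\cS'$ defined with $\Sigma_p$.

It remains to exclude $\cS'$. An element $\gamma\in E$ of norm one lies in the centre of $G(F)$, so it fixes $\Theta$ and the Gaussian. By \eqref{split} and \eqref{unit} it multiplies $\cS'$ by $\prod_{w\in\Sigma_p}|\gamma|_w^4$. This is not a $p$-adic unit for suitable $\gamma$. As $\Theta$ is non-zero on $\cS'$, it is unbounded there.
\end{proof}
We rescale $\Theta$ so that $\Theta(\cS)\subset\OO$.

\subsection{Definition of the periods}
A \emph{test datum} $\bd=(f,\Phi_S)$ consists of an $\OO$-valued $f\in\pi^B$, spherical outside $S$, and of $\Phi_S\in\bigotimes_{v\in S,\,v\nmid p}\cS_v$. Fix a neat open compact subgroup $K_S$ of $\prod_{v\in S,\,v\nmid p}G_v$ such that $K_S$ fixes $f$ and $K_S\times K_S$ fixes $\Phi_S$.

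Let $Q$ be an auxiliary set, let $\cG$ be a finite quotient of $\Gamma_Q$, and let $r$ be large. Put
\[K_v=1+p^rM_2(\cO_{E_w})\quad(v\mid p),\qquad K_v=1+\varpi_wM_2(\cO_{E_w})\quad(v\in Q).\]
At these places let $\Phi_v=\mathbf 1_{K_v}$. This is a tensor product of functions of the two rows, and it is fixed by $K_v\times K_v$. Outside $S\cup Q$ let $K_v$ be hyperspecial and $\Phi_v$ spherical. With $K=\prod K_v$ and $\Phi=\bigotimes\Phi_v$, define
\begin{equation}\label{period}
\cP_\bd(h)=\sum_{g\in G(F)\bs G(\A_f)/K}f(g)\,\theta_{\omega(h)\Phi}(g,g)\,[g]\in\C[\cG],\qquad h\in H(F)\bs H(\A_f).
\end{equation}
The function $\mathbf 1_{K_v}$ for $r$ is the trace of the one for $r+1$, so \eqref{period} does not depend on $r$. By Lemma \ref{integral}, the elements $\cP_\bd(1)$ define a measure
\[\cP_\bd\in\OO[[\Gamma_Q]].\]
If $h$ is supported on the places of $S$ prime to $p$, then $\cP_\bd(h)$ is a constant multiple of the period of another test datum. The constant does not depend on $Q$.

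\begin{lm}\label{equiv}
\begin{enumerate}
\item There is an open compact subgroup $K_H\subset H(\A_f)$, hyperspecial outside $S$ and depending only on $\bd$, under which $\cP_\bd(h)$ transforms by a character $K_H\to\cG$ that factors through $\det$.
\item For every $h$, the function $s\mapsto\cP_\bd(sh)$ has integral zero on $[\SU(W)]$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Only the places above $p$ and those in $Q$ need an argument. There $K_v$ is normal in $\GL_2(\cO_{E_w})$, so a left translate of $\mathbf 1_{K_v}$ by $k\in\GL_2(\cO_{E_w})$ is also a right translate. Take $k$ in a subgroup that fixes $f$ and on which the splitting characters are trivial. Changing $g$ in \eqref{period} then produces the factor $[k]^{\pm1}$.

(2) At a split $v\notin S\cup Q$, the function $\mathbf 1_{M_2(\cO_{E_w})}$ intertwines the Hecke operators of $G_v$ and $H_v$. So $\phi(\cP_\bd(h))$ is a Hecke eigenfunction with an eigenvalue of absolute value $|a_v|\le2\sqrt{q_v}$. It is therefore orthogonal to all one-dimensional automorphic representations.
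\end{proof}

\section{Theta periods and the $p$-adic $L$-function}\label{S3}
\begin{thm}\label{analytic} After enlarging $S$, there are finitely many pairs of test data $(\bd_j,\bd_j')$ and an integer $m\geq0$ with the following property. For every auxiliary set $Q$ there is $\cL_Q\in\OO[[\Gamma_Q]][1/p]$ such that:
\begin{enumerate}
\item $p^m\cL_Q$ lies in the ideal of $\OO[[\Gamma_Q]]$ generated by the products $\cP_{\bd_j}\cP_{\bd_j'}$;
\item the image of $\cL_Q$ under $\Gamma_Q\to\Gamma$ is $\cL$;
\item $\phi(\cL_Q)\in\OO$ for every character $\phi$ of $\Gamma_Q$ of finite order.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: complex conjugation.} Choose $u\in B^\times$ with $ueu^{-1}=\bar e$ for $e\in E$. Conjugation by $u$ is a conjugate-linear involution of $V$. It induces an involution $g\mapsto\bar g$ of $G$, with $[\bar g]=[g]^{-1}$. For $f\in\pi^B$, the function $f^*(b)=\overline{f(bu^{-1})}$ lies in $\pi^B$, and $f^*(g)=\overline{f(\bar g)}$.

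Combining this with the conjugation of coordinates on $W$, we get an $F$-rational involution of $\mathbb W$ that reverses the symplectic form. In the Schr\"odinger model on its fixed Lagrangian, let $\Phi^*$ be the complex conjugate of $\Phi$. Then $\Theta(\Phi^*)=\overline{\Theta(\Phi)}$, up to the constant by which we rescaled $\Theta$. The map $*$ is a product of local antilinear involutions, which preserve the Gaussian and the spherical vectors.

At a split place the involution of $\mathbb W$ exchanges the two Lagrangians. So in the model \eqref{split},
\begin{equation}\label{star}\overline{\Phi^*}(x)=c_v\,\widehat\Phi(A_v\,{}^tx\,A_v'),\end{equation}
where $\widehat\Phi$ is the Fourier transform, $c_v\ne0$, and $A_v,A_v'$ are fixed invertible matrices. For $v\notin S$ we have $c_v=1$ and $A_v,A_v'\in\GL_2(\cO_{E_w})$.

The operators $\Phi\mapsto(\omega(g)\Phi^*)^*$ and $\omega(\bar g)$ induce the same automorphism of the Heisenberg group. So they differ by an automorphic character of $G$. By \eqref{split} and \eqref{star} this character is trivial at all split places, hence trivial. Thus, up to the same constant,
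\begin{equation}\label{conj}\overline{\theta_\Phi(f\phi)(h)}=\theta_{(\omega(h)\Phi)^*}(f^*\phi)(1).\end{equation}

\emph{Step 2: local data.} At a non-split $v\in S$ we choose data with $Z_v\ne0$. At a split $v\in S$ prime to $p$, the Nullstellensatz gives finitely many data and Laurent polynomials $b_i$ with $\sum_ib_iZ_{v,i}=1$.

For $v\mid p$ or $v\in Q$, take $\Phi_{1,v}=\mathbf 1_{K_v}$ and $\Phi_{2,v}=\mathbf 1_{K_v}^*$. In \eqref{GJ} we have $I(\Phi_1,\chi)f_1=\vol(K_v)f_1$. By \eqref{star} and the invariance of $K_v$ under transposition, $\overline{\Phi_2}$ is a two-sided translate of $\widehat{\mathbf 1}_{K_v}$. The functional equation of \cite{GJ} turns the second operator into $\vol(K_v)\gamma(\half,\pi_v\ot\chi,\psi_v)$ times a fixed translation. We obtain
\[Z_v(\phi)=c_v'\,\vol(K_v)^2\,\chi(\det A_vA_v')\,e_w(\lambda\phi).\]
The constant $c_v'$ does not depend on $\phi$ or $r$. For $v\mid p$ it is non-zero for a suitable fixed choice of $f_{1,v},f_{2,v}$. For $v\in Q$, with spherical vectors, it is $1$.

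\emph{Step 3: the global identity.} The integrand in \eqref{rallis} is invariant under an open compact subgroup of $H(\A_f)$ independent of $\phi$ and $Q$. Indeed, at $v\mid p$ and $v\in Q$ each theta lift transforms by a character, by the local argument of Lemma \ref{equiv}(1) and by \eqref{conj}. The two characters agree, because $Z_v$ is $H_v$-invariant and non-zero.

So the integral is a fixed finite sum over points $h_i$. By weak approximation, and after enlarging $S$, we may take the $h_i$ supported on the places of $S$ prime to $p$. By \eqref{conj}, each term is a constant times $\vol(K)^2\phi(\cP_\bd\cP_{\bd'})$ for two test data $\bd,\bd'$. The volumes cancel those of Step 2.

Summing over the data, we find $b_j\in\Lambda_\OO[1/p]$, independent of $Q$, and $\gamma_Q\in\Gamma_Q$ such that $\cL_Q'=\gamma_Q\sum_jb_j\cP_{\bd_j}\cP_{\bd_j'}$ satisfies
\[\phi(\cL_Q')=\Omega^{-1}L(\half,\pi_E\ot\lambda\phi)\prod_{w\in\Sb_p}e_w(\lambda\phi)\prod_{v\in Q}e_w(\lambda\phi)\]
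for all $\phi$ of finite order. For $v\in Q$ the factor $e_w(\lambda\phi)$ is $p$-integral. So Theorem \ref{hsieh}, applied to the twists $\lambda\eta$, gives (3) for $\cL_Q'$.

If $\phi$ factors through $\Gamma$, then $e_w(\lambda\phi)$ for $v\in Q$ is the value at $\phi$ of an element of $\Lambda$. By Definition \ref{aux}(2) this element is congruent to $16$ modulo the maximal ideal. Hence $\cL_Q'$ maps to a unit multiple of $\cL$. Dividing by this unit gives $\cL_Q$.
\end{proof}

\section{Theta classes and the reciprocity law}\label{S4}
In this section we fix $\bd$, $Q$, $\cG$ and an integer $N\geq1$. Put $\bar R=\cO/p^N[\cG]$ and $\bar M=M_Q\ot_{R_Q}\bar R$.

A prime $\fq\notin S\cup Q$ of $F$, of norm $q$, is \emph{admissible} if it is inert in $E$ and
\[q\not\equiv\pm1\pmod p,\qquad a_\fq\equiv q+1\pmod{p^N}.\]
Fix such a prime. The order of $\GL_2(\F_q)$ is prime to $p$, and $\hl\Psi_Q$ is trivial on $G_{E_\fq}$. The Frobenius of $E_\fq$ has eigenvalues $1$ and $q^2$ on $T/p^N$. So $H^1(I_\fq,\bar M)^{\Frob}$ is free of rank one over $\bar R$. We write $\partial$ for the restriction map to this module.

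\subsection{The Schwartz functions at $\fq$}\label{S41}
Let $L_0\subset V_\fq$ be the self-dual lattice, and let $L_1\subset L_0$ be a lattice with dual $\varpi^{-1}L_1$. Their stabilizers $K_0,K_1$ fix adjacent vertices of the tree of $B_\fq^\times$. Let $U_1\simeq\GL_2(\cO_{F_\fq})$ be the maximal compact subgroup of $B_\fq^\times$ at the second vertex, and let $f_1$ be the translate of $f$ fixed by $U_1$.

The plane $W_\fq$ is split, so $\omega_\fq$ has a model on $\cS(V_\fq)$. The diagonal $G_\fq$ acts linearly. The unipotent elements of $H_\fq$ act by $\psi(b\Nrd x)$, and the Weyl element acts by the Fourier transform. The spherical vector is $\mathbf 1_{L_0}$, fixed by the hyperspecial subgroup $K_{H,0}$. The vector $\mathbf 1_{L_1}$ is fixed by an adjacent maximal compact subgroup $K_{H,1}$. Put $J=K_{H,0}\cap K_{H,1}$. These formulas give Eichler's relation
\begin{equation}\label{eichler}
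\sum_{k\in K_{H,0}/J}\omega(k)\mathbf 1_{L_1}=\mathbf 1_{L_1}+q^{-1}\mathbf 1_{\{x\in\varpi^{-1}L_1:\ \Nrd x\in\cO_{F_\fq}\}}=q^{-1}\sum_{L}\mathbf 1_L,
\end{equation}
where $L$ runs over the $q+1$ self-dual lattices containing $L_1$.

The subgroup $\mu_{q+1}$ of $\mathrm U(W_1)_\fq$ is a set of representatives for $K_{H,0}/J$. Decompose $\mathbf 1_{L_1}=\sum_\xi\Phi_\xi$ under the characters $\xi$ of $\mu_{q+1}$. Each $\Phi_\xi$ lies in $\cS_\fq$ and is fixed by the diagonal $K_1$.

Define $\cP'(h)$ by replacing $(f,\mathbf 1_{L_0},K_0)$ with $(f_1,\mathbf 1_{L_1},K_1)$ in \eqref{period}. Define $\cP'_\xi(h)$ in the same way with $\Phi_\xi$. The lattices $L$ in \eqref{eichler} are permuted transitively by $K_1$, and the average of $f_1$ over $K_0$ is $a_\fq f/(q+1)$. So \eqref{eichler} computes the term $\xi=1$, and we get
\begin{equation}\label{decomp}
\cP'(h)=\frac{a_\fq}{q(q+1)}\,\cP_\bd(h)+\sum_{\xi\ne1}\cP'_\xi(h).
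\end{equation}
The coefficient of $\cP_\bd(h)$ is a $p$-adic unit.

Fix $\xi\neq1$. Let $\theta(g_1,g_2)$ be the theta function of $\Phi^\fq\ot\Phi_\xi$. It belongs to $\mathcal F\ot\mathcal F$, where $\mathcal F$ is the module of smooth $\OO$-valued functions on $G(F)\bs G(\A_f)/K^\fq$.

At a split place $w$ outside $S\cup Q$, let $T_w$ and $Z_w$ be the Hecke operators of $\operatorname{diag}(\varpi_w,1)$ and $\operatorname{diag}(\varpi_w,\varpi_w)$. Applying \eqref{split} to the spherical vector shows that, in the $i$-th variable, $\theta$ satisfies
\begin{equation}\label{hecke}T_w=q_w^{1/2}\big(\mu_{i,w}(\varpi_w)+\mu_{i,w}(\varpi_w)^{-1}Z_w\big).\end{equation}

Every automorphic representation of $G$ occurs in the restriction of a representation $\pi'\boxtimes\nu$ of $B^\times\times E^\times$ \cite{LL}. The same holds for other quaternion algebras. On such a restriction, \eqref{hecke} says that $T_v$ acts on $\pi'$ by $q_v^{1/2}(\chi_w(\varpi_w)+\chi_{\bar w}(\varpi_{\bar w}))$, where $\chi=\mu_i/\nu^c$. These eigenvalues determine the Galois representation of $\pi'$ on $G_E$. Hence
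\begin{equation}\label{AI}\pi'\text{ is the automorphic induction of }\chi=\mu_i/\nu^c.\end{equation}

\begin{lm}\label{type} There is an irreducible representation $\tau=\tau_0\ot\nu_0$ of $K_1$, with $\tau_0$ a cuspidal representation of $\GL_2(\F_q)$ and $\nu_0$ a character of $\F_{q^2}^\times$, such that $\theta$ is $\tau$-isotypic in the first variable and $\tau^\vee$-isotypic in the second.\end{lm}
\begin{proof}
The centre of the $i$-th copy of $G_\fq$ acts on $\omega_\fq$ as $\mathrm U(W_i)_\fq$ does. So the two centres act on $\theta$ through $\xi^{\pm1}$ and $\xi^{\mp1}$. In \eqref{AI}, the restriction of $\chi/\chi^c$ to the units at $\fq$ is therefore a fixed non-trivial tame character. Thus $\pi'_\fq$ is a twist of a supercuspidal representation of depth zero.

The vector $\Phi_\xi$ is fixed by the lattice $\mathbb L=L_1\ot\Lambda_W$ of the Heisenberg group, where $\Lambda_W$ is the self-dual lattice of $W_\fq$. The space of $\mathbb L$-fixed vectors is irreducible under $\mathbb L^\perp$. In each copy of $K_1$, the first congruence subgroup of $\SL_2(\cO_{F_\fq})$ acts trivially on $\mathbb L^\perp/\mathbb L$. It therefore acts on this space by a character. This character is invariant under conjugation by $\SL_2(\cO_{F_\fq})$, so it is trivial.

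In a supercuspidal representation of depth zero, the vectors fixed by this congruence subgroup form a single cuspidal representation of $\GL_2(\F_q)$. Twisting $\pi'$ and $\nu$ by inverse characters of the norm does not change the restriction to $\widetilde G$. So the resulting type depends only on $\xi$. The types in the two variables are dual, because $\theta$ is fixed by the diagonal $K_1$.
\end{proof}

\subsection{Shimura curves}
Let $B'$ be obtained from $B$ by changing the invariants at $\fq$ and at one infinite place. Let $X_\infty$ be its tower of Shimura curves over $F$. We use the model for which the $\pi'$-part of $H^1$ is the Galois representation on which a geometric Frobenius has trace equal to the eigenvalue of $T_v$ \cite{Ca1}. After the choice of a base point, the geometric components give a map $\det:\bar X_\infty\to G_F^{\rm ab}$.

Fix a level $U^\fq$ that is maximal outside $S$, is neat modulo the centre, and fixes $f$. Shrinking $K_S$ if necessary, we assume that $U^\fq\A_f^\times$ contains the image of $K^\fq$. Put
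\[X=X_\infty/U^\fq\cO_{B'_\fq}^\times\A_f^\times,\qquad
\bar Y=\{(x,e)\in\bar X_\infty\times G_E^{\rm ab}:\det x=e\bar e\}\big/\A_f^\times K^\fq K'_\fq.\]
Here $K_\fq'$ consists of the pairs of principal units of $B'_\fq$ and $E_\fq$ with equal norms.

The curve $\bar Y$ is a unitary Shimura curve, and it has two conjugate models $Y$ over $E$. In \emph{model I}, a character $\nu$ of $G_E^{\rm ab}$, viewed as a function of $e$, transforms under $G_E$ by $\nu$. In \emph{model II} it transforms by $\nu^c$. There is a natural map $\mathrm{pr}:Y\to X_E$. The function $[\,\cdot\,]=e^{-1}$, with values in $\cG$, is locally constant on $\bar Y$.

The subgroup $\mu_{q+1}$ of norm one units of $B'_\fq$ acts on $Y$ and fixes each geometric component. Let $\mathbf e$ be the idempotent complementary to its invariants. Then $\mathbf eH^i(\bar Y,\cO)=0$ for $i\ne1$.

Let $\mathrm{DL}$ be the Deligne--Lusztig curve of $\GL_2(\F_q)$. It is an $\F_{q^2}^\times$-torsor over $\mathbf P^1\smallsetminus\mathbf P^1(\F_q)$, its components are indexed by a map $\det:\mathrm{DL}\to\F_q^\times$, and $H^1_c(\mathrm{DL})$ contains every cuspidal representation. Put
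\[Z=\{(y,t)\in\mathrm{DL}\times\F_{q^2}^\times:\det y=t^{q+1}\}/\F_q^\times.\]
The group $K_1$ acts on $Z$ through a finite quotient of order prime to $p$. Let $\breve F$ be the completed maximal unramified extension of $F_\fq$, and let $L/\breve F$ be the extension of degree $q^2-1$. We use two facts.
\begin{enumerate}
\item[(a)] The curve $X_{\breve F}$ has a regular semistable model $\mathcal X$ with rational components. The vertices of its dual graph form two copies of $\mathcal V=B^\times\bs B_f^\times/U^\fq U_1\A_f^\times$, joined by the correspondence $T_\fq$. The Frobenius of $E_\fq$ acts trivially on the graph.
\item[(b)] Let $\mathcal Y$ be the normalization of $\mathcal X$ in $Y_L$. Above the smooth loci of the components in the first copy of $\mathcal V$, the model $\mathcal Y$ is smooth, with special fibre
\[Y^0=G(F)\bs\big(G(\A_f)\times Z\big)/K^\fq K_1.\]
This description is compatible with the Hecke operators away from $\fq$ and with the map to $\mathcal V$. The group $\operatorname{Gal}(L/\breve F)$ acts through an action on $Z$ that commutes with $K_1$.
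\end{enumerate}
Fact (a) is the \v Cerednik--Drinfeld theorem over $F$ \cite{Va,BZ}. The same theorem uniformizes $X_\infty$, at the level of the principal units of $B'_\fq$, by the first Drinfeld covering. Above a vertex, this covering has a smooth model over $L$ with special fibre $\mathrm{DL}$ \cite{Te}, \cite[\S2]{Wr}. So the corresponding part of the reduction is the quotient of $B_f^\times\times\mathrm{DL}$ by $U_1$ and the closure of $B^\times$. For a suitable base point, $\det(b,y)=\Nrd(b)\det(y)$ on it. Taking the fibre product that defines $\bar Y$ gives (b).

\subsection{The classes}
Cohomology with coefficients in $\OO$ means cohomology with coefficients in $\cO$, tensored with $\OO$.

The type $\tau$ of Lemma \ref{type} occurs in $H^1_c(Z,\OO)$. The cohomology of the boundary of $Z$ has no cuspidal constituent, and neither has $H^1_c(Z/\mu_{q+1})$. So the cup product puts the $\tau$- and $\tau^\vee$-isotypic parts in perfect duality, and $\mathbf e$ is the identity on them. All the finite groups involved have order prime to $p$. We can therefore choose $K_1$-embeddings
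\[i:\tau^\vee\to H^1_c(Z,\OO),\qquad i':\tau\to H^1_c(Z,\OO)\]
that are dual under the cup product, and on whose images $\operatorname{Gal}(L/\breve F)$ acts by inverse characters.

Let $(v_a)$ and $(v_a^\vee)$ be dual bases of $\tau$ and $\tau^\vee$. By Lemma \ref{type} and the invariance under the diagonal $K_1$, we can write
\[\theta=\sum_j\sum_aF_j(v_a)\ot F_j'(v_a^\vee),\qquad F_j\in\Hom_{K_1}(\tau,\mathcal F),\quad F_j'\in\Hom_{K_1}(\tau^\vee,\mathcal F).\]
By (b) we have $H^1_c(Y^0,\OO)=(\mathcal F\ot H^1_c(Z,\OO))^{K_1}$. Put
\[\alpha^0=\sum_j\Big(\sum_aF_j(v_a)\ot i(v_a^\vee)\Big)\ot\Big(\sum_aF_j'(v_a^\vee)\ot i'(v_a)\Big)\in H^1_c(Y^0,\OO)^{\ot2}.\]
The curve $Y^0$ is a disjoint union of copies $Z_g$ of $Z$, indexed by $G(F)\bs G(\A_f)/K^\fq K_1$. With $\Delta$ the diagonal embedding, we have by construction
\begin{equation}\label{degree}\int_{Z_g}\Delta^*\alpha^0=\theta(g,g).\end{equation}
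Let $\alpha\in(\mathbf eH^1(\bar Y,\OO))^{\ot2}$ be the image of $\alpha^0$ under specialization.

\begin{lm}\label{eigen} Either $G_E$ acts on $\alpha$ by $\hl^{-1}\varepsilon^{-1}$ in model I, or it acts by $\hl\varepsilon^{-1}$ in model II.\end{lm}
\begin{proof}
Write $\chi_0$ for the Galois character attached to $\chi|\cdot|^{-1/2}$. In the $i$-th variable, $\alpha$ satisfies \eqref{hecke} and has the same central character at $\fq$ as $\theta$. So it lies in a sum of restrictions of spaces $H^1(\bar X_\infty)[\pi']\ot\nu$, with $\pi'$ as in \eqref{AI}. The group $G_E$ acts on $H^1(\bar X_\infty)[\pi']$ semisimply, through $\chi_0$ and $\chi_0^c$. After the twist by $\nu$ or $\nu^c$, these two characters become
\[\mu_{i,0}\,\nu/\nu^c\ \text{ and }\ \mu_{i,0}^c\quad\text{(model I)},\qquad\mu_{i,0}\ \text{ and }\ \mu_{i,0}^c\,\nu^c/\nu\quad\text{(model II)}.\]
On $I_\fq$ the character $\mu_{i,0}$ is trivial, while $\nu/\nu^c$ is a fixed non-trivial character.

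In model I, the group $I_\fq$ acts on the two variables of $\alpha$ by inverse characters. If they are trivial, only the characters $\chi_0^c$ occur in both variables. If they are not, only the characters $\chi_0$ occur, and we use model II. The lemma follows since $\mu_{1,0}\mu_{2,0}=\hl\varepsilon^{-1}$ and $\hl^c=\hl^{-1}$.
\end{proof}

We treat the first case. In the second, the construction below gives a class for $(\hl\Psi_Q)^{-1}$, and we replace it by its conjugate under a Frobenius element of $G_{F_\fq}$. This changes its residue only by a sign.

The idempotent $\mathbf e\ot\mathbf e$ kills the geometric cohomology of $Y\times Y$ outside degree two. So $\alpha$ lifts uniquely to
\[\widetilde\alpha\in(\mathbf e\ot\mathbf e)H^2(Y\times_EY,\OO(1)\ot\hl).\]
Let $\Psi_\cG$ be the free $\cO[\cG]$-module of rank one on which $G_E$ acts tautologically. In model I, the function $[\,\cdot\,]$ is a global section of $\Psi_\cG$ on $Y$. Hence we can form
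\[\mathrm{pr}_*\big([\,\cdot\,]\,\Delta^*\widetilde\alpha\big)\in H^2(X_E,\OO(1)\ot\hl\Psi_\cG).\]

Let $\mathbb T$ be the Hecke algebra of $X$ generated by the $T_v$ with $v\notin S\cup\{\fq\}$. Put $\mathfrak I=(p^N,T_v-a_v)$ and $\fm=(\fm_\cO,\mathfrak I)$. As $\rho$ is residually irreducible, only $H^1(\bar X)$ survives localization at $\fm$. With $\cT=H^1(\bar X,\cO(1))_\fm$, we obtain a class
\[\kappa^0\in H^1(E,\cT\ot\hl\Psi_\cG)\ot\OO.\]

\subsection{The reciprocity law}
\begin{thm}\label{recip} For $\xi\ne1$ there is a class $\kappa\in H^1(E,\bar M)\ot\OO$ with the following properties.
\begin{enumerate}
\item It is unramified outside $S\cup Q\cup\{\fq\}$.
\item For $w\in\Sb_p$ and $g\in G_{E_w}$, the element $\det(1-g\,|\,M)\in\Lambda$ kills $\loc_w\kappa$.
\item For a suitable basis of $H^1(I_\fq,\bar M)^{\Frob}$, we have $\partial\kappa=\cP'_\xi(1)$ in $\bar R\ot\OO$.
\end{enumerate}
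\end{thm}
\begin{proof}
\emph{Step 1: level raising.} We recall Grothendieck's description of the monodromy, as used in \cite{BD,N2}. By (a), and since $q^2\not\equiv1\pmod p$, the module $H^1(I_\fq,\cT)$ is the direct sum of two eigenspaces of the Frobenius of $E_\fq$, with eigenvalues $1$ and $q^{-2}$. The first is the $\fm$-part of the component group of the Jacobian. Equivalently, it is the $\fm$-part of the cokernel of the Laplacian on $\cO[\mathcal V\sqcup\mathcal V]$. The residue of the class of a divisor supported on sections is its multidegree.

The function $(f_1,f_1)$ is harmonic modulo $p^N$, because $a_\fq\equiv q+1$. After scaling $f$ we may assume that $f_1$ takes values in $\cO$; in general we treat the finitely many members of an $\cO$-rational basis separately. We get a linear form
\[\ell:\cT\to\cT_{I_\fq}=H^1(I_\fq,\cT)(1)\to\cO/p^N.\]
It kills $\mathfrak I\cT$, and it transforms under $G_{E_\fq}$ by $\varepsilon$.

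By \cite{Ca2} there is a representation $\rho_\fm$ of rank two over $\mathbb T_\fm$, determined by its trace, such that $\cT=\rho_\fm\ot_{\mathbb T_\fm}\mathcal M$ for a module $\mathcal M$ with trivial Galois action. Thus $\cT/\mathfrak I\cT=T/p^N\ot\mathcal M/\mathfrak I\mathcal M$. It follows that $\ell=\ell_0\ot\ell_1$, where $\ell_0$ is the projection of $T/p^N$ to its $q^2$-eigenline. Define $\kappa$ as the image of $\kappa^0$ under the $G_F$-map $1\ot\ell_1:\cT\to T/p^N$.

\emph{Step 2: proof of (3).} The degree of $L/\breve F$ is prime to $p$, so we may compute the residue over $L$. There $\hl$ is trivial. The class $\alpha^0$ extends by zero to the special fibre of $\mathcal Y\times\mathcal Y$. By proper base change it gives a class in $(\mathbf e\ot\mathbf e)H^2((Y\times Y)_L)$ with geometric image $\alpha$. By uniqueness, this class is the restriction of $\widetilde\alpha$.

Hence $\Delta^*\widetilde\alpha$ comes from the class $\Delta^*\alpha^0\in H^2_c(Y^0,\OO(1))$. The fundamental class of a component of $Y^0$ maps to the Chern class of a section of $\mathcal Y$ through that component. The image of such a section in $X$ reduces to a smooth point of the component of $\mathcal X$ below it. The function $[\,\cdot\,]$ has the constant value $[g]$ on $Z_g$.

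By \eqref{degree}, the residue of $\kappa^0$ is therefore the class of $\sum_g\theta(g,g)[g]\cdot(g)$, where $(g)$ is the image of $g$ in the first copy of $\mathcal V$. Applying $\ell$ gives $\sum_gf_1(g)\theta(g,g)[g]=\cP'_\xi(1)$.

\emph{Step 3: proof of (1).} At a place $w$ outside $S\cup Q\cup\{\fq\}$, the module $\cT\ot\hl\Psi_\cG$ is unramified, torsion-free and pure of weight $-1$. So $H^1(I_w,\cT\ot\hl\Psi_\cG)$ has no Frobenius invariants.

\emph{Step 4: proof of (2).} Choose an integral Hecke operator $t_0$ that kills $H^0(\bar X)$ and $H^2(\bar X)$ and is invertible on $H^1(\bar X,\Q_p)$. We can take $t_0=T_v-q_v-1$ for a prime $v$ that splits completely in a large ray class field.

Over the field cut out by $\cG$, consider the cycles in $Y\times Y\times X$ given by the diagonal images of the fibres of $[\,\cdot\,]$. Applying $(q+1)^2\,\mathbf e\times\mathbf e\times t_0$ makes them homologically trivial. For a character $\phi$ of $\cG$, the class $t_0\phi(\kappa^0)$ is, up to a constant, the contraction with $\alpha$ of a linear combination of their Abel--Jacobi images. Such images lie in $H^1_g$ at $w$ by \cite[Thm.~B]{NN}.

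For $w\in\Sb_p$, the representation $V'=\cT\ot\hl\phi\ot\Q$ has Hodge--Tate weights $-1$ and $0$, where $\varepsilon$ has weight $1$. It is also pure of weight $-1$. So all three terms in the Bloch--Kato formula
\[\dim H^1_g(E_w,V')=\dim D_{\rm dR}(V')/\mathrm{Fil}^0+\dim H^0(E_w,V')+\dim D_{\rm cris}(V'^*(1))^{\varphi=1}\]
vanish. Hence $\loc_w\kappa^0$ is torsion. It therefore comes from $H^0(E_w,\cT\ot\hl\Psi_\cG\ot\Q_p/\Z_p)\ot\OO$.

Let $x$ be the scalar by which $g$ acts on $\hl\Psi_\cG$. By the Cayley--Hamilton theorem, this $H^0$ is killed by $1-x\operatorname{tr}\rho_\fm(g)+x^2\varepsilon(g)$. Modulo $\mathfrak I$ this element is $\det(1-g\,|\,M)$, because the $\eta_v$ are trivial at $w$.
\end{proof}

In the last sentence of the first paragraph of Step 1 we used only that an $\OO$-valued $f$ is an $\OO$-linear combination of $\cO$-valued elements of $\pi^B$ of the same level. All the statements of the theorem are linear in $f$.

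\section{Annihilation of the Selmer group}\label{S5}
Put $\fa_Q=\Ann_{R_Q}H^2(C_Q)$.

\begin{prop}\label{ann} Let $\bd$ be a test datum. After enlarging $S$, there is a non-zero $\fe\in\Lambda$ such that $\fe\,\cP_\bd\in\fa_Q\,\OO[[\Gamma_Q]]$ for every auxiliary set $Q$.\end{prop}
\begin{proof}
Let $K_H$ be as in Lemma \ref{equiv}. Choose representatives $h_i$ for $H(F)\bs H(\A_f)/K_H$ that are trivial at $p$, and enlarge $S$ to contain their supports. Below, $\fe_1,\fe_2,\dots$ denote non-zero elements of $\Lambda$ that do not depend on $Q$, $\cG$, $N$ or $\fq$.

We have $H^2(C_Q)\ot\bar R=H^2(C_Q\ot^L\bar R)$. By \eqref{fun} and passage to the limit, it suffices to find $\fe$ such that $\fe\,\cP_\bd$ kills $H^2(C_Q\ot^L\bar R)\ot\OO$ for all $\cG$ and $N$.

\emph{Step 1.} Let $\mathfrak S$ be the group of classes in $H^1(G_{S\cup Q},\bar M^\vee(1))$ that are trivial at all places above $S$ outside $\Sb_p$. The $\eta_v$ are trivial at $S$, so the local complexes there are base changes from $\Lambda$. By Lemma \ref{local}(2), some $\fe_1$ kills $H^1(E_w,\bar M)$ for $w\nmid p$ above $S$, and kills $H^0(E_w,\bar M^\vee(1))$ for all $w$ above $S$. By Poitou--Tate duality,
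\[\fe_1^2\Ann(\mathfrak S)\subset\Ann H^2(C_Q\ot^L\bar R).\]

\emph{Step 2.} Let $\fq$ be admissible, and let $\mathfrak b\subset\bar R\ot\OO$ be the annihilator of $\loc_\fq(\mathfrak S)\ot\OO$. Pair $s\in\mathfrak S$ with the class $\kappa$ of Theorem \ref{recip}, and use that the local pairings sum to zero. Only $\fq$ and $\Sb_p$ contribute. The terms at $\Sb_p$ are killed by a fixed non-zero element of $\Lambda$, by Theorem \ref{recip}(2). At $\fq$, the residue module is dual to $H^1_{\rm ur}(E_\fq,\bar M^\vee(1))$.

We apply this to the finitely many test data obtained by translating $\bd$ by the $h_i$. This gives $\fe_2$ such that
\[\fe_2\,\cP'_\xi(h_i)\in\mathfrak b\qquad\text{for all $i$ and all }\xi\ne1.\]
Here $\fe_2$ includes a fixed power of $p$ that makes all the periods integral.

\emph{Step 3.} We have $K_{H,0}=\mu_{q+1}J$. So \eqref{decomp} and Lemma \ref{equiv}(1), which applies equally to the $\cP'_\xi$ away from $\fq$, show that
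\[\fe_2\,\cP'(h)\equiv\frac{a_\fq}{q(q+1)}\,\fe_2\,\cP_\bd(h)\pmod{\mathfrak b}\qquad\text{for all }h.\]
The left side is invariant under $K_{H,1}$ and the right side under $K_{H,0}$. These two groups generate a group containing $\SU(W)(F_\fq)$. By strong approximation, $s\mapsto\fe_2\cP_\bd(s)$ is constant modulo $\mathfrak b$ on $\SU(W)(\A_f)$.

By Lemma \ref{equiv}, the sum of this function over a fixed finite set of double cosets is zero. Hence $\fe_3\,\cP_\bd\in\mathfrak b$, where $\fe_3$ is $\fe_2$ times the number of these cosets.

\emph{Step 4.} It remains to find $\fe_4$ that kills every $s\in\mathfrak S$ with $\loc_\fq s=0$ for all admissible $\fq$. Put $\chi=\hl\Psi_Q$. Let $E'$ be the extension of $E$ cut out by $T/p^N$ and by $\chi$ with values in $\bar R$. It is Galois over $F$. The element $g_0$ is central in $\operatorname{Gal}(E'/E)$ and acts on $\bar M^\vee(1)$ by $-1$. So $s$ is determined by the homomorphism $s|_{G_{E'}}$.

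For $x\in G_{E'}$, a prime with Frobenius close to $g_1x$ is admissible. Let $\mathrm{p}_1$ be the projection of $\bar M^\vee(1)$ to the $1$-eigenspace of $g_1^2$. By the Chebotarev density theorem, $\mathrm p_1s((g_1x)^2)=0$ for all $x\in G_{E'}$. Subtracting the case $x=1$ gives
\[\mathrm p_1s(x)+\mathrm p_1s(g_1^{-1}xg_1)=0.\]

By Lemma \ref{local}(3) there is $\gamma\in G_E$ with $\rho(\gamma)=1$ and $\Psi(\gamma)\neq1$. Multiplying it by inertia elements at $Q$, we may assume that all $\eta_v(\gamma)=0$. Replacing $x$ by $\gamma x\gamma^{-1}$ multiplies the two terms above by $\chi(\gamma)^{-1}$ and $\chi(\gamma)$. So $\fe_4=\chi(\gamma)^2-1\in\Lambda$ satisfies $\mathrm p_1(\fe_4s(G_{E'}))=0$. The group $\fe_4s(G_{E'})$ is stable under $\SL_2(\Z_p)$, so it is zero.

We may therefore take $\fe=\fe_1^2\fe_3\fe_4$.
\end{proof}

\section{Patching and the proofs of the theorems}\label{S6}
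We now fix $S$ so that Theorem \ref{analytic} holds and Proposition \ref{ann} holds for all the $\bd_j,\bd_j'$. Then there is a non-zero $\fe\in\Lambda$ such that
\begin{equation}\label{square}\fe\cdot p^m\cL_Q\in\fa_Q^2\,\OO[[\Gamma_Q]]\qquad\text{for every auxiliary set }Q.\end{equation}
Taking $Q=\emptyset$ shows that $H^2(C)$ is torsion, so $D\ne0$.

\subsection{The choice of auxiliary primes}
Fix a good prime $P$. Put $A=\Lambda/P$, and let $K$ be its fraction field. Let $h=\dim_KH^1(C\ot K)$, which is even by Lemma \ref{complex}. Fix a non-principal ultrafilter on the integers $n\geq1$; all limits are taken along it.

Let $Q_n$ be auxiliary sets of depth $n$, each with $s$ elements, and put $R=\Lambda[[T_1,\dots,T_s]]$. Then $R_{Q_n}$ is the quotient of $R$ by the elements $(1+T_k)^{p^n}-1$. By Lemma \ref{complex}(1) and the uniqueness of minimal complexes, $C_{Q_n}$ is represented by the reduction of a matrix $\bM_n$ over $R$ with constant term $\bM$. As $R$ is compact, $\bM_\infty=\lim\bM_n$ exists. Its derivatives $\partial\bM_\infty/\partial T_k$ at $T=0$ induce maps
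\[\beta_k:\ker(\bM\ot K)\to\operatorname{coker}(\bM\ot K)\]
between $K$-vector spaces of dimension $h$.

\begin{lm}\label{bock} We can choose $s$ and the $Q_n$ so that, in suitable bases, the $K$-span of the $\beta_k$ contains all alternating matrices of size $h$.\end{lm}
\begin{proof}
We may assume that $h>0$. Write $M_A=M/PM$. Choose $h$ classes in $H^1(C\ot^LA)$ that form a $K$-basis, and let $a_1,\dots,a_h$ be the underlying cocycles of $G_S$ with values in $M_A$. Let $b_j=a_j^c$, with values in $M_A^c$. The cup product of Selmer complexes makes each $b_j$ a linear form on $H^2(C\ot^LA)$.

The classes $a_i\cup b_j\in H^2(G_S,A(1))$ are locally trivial. Since the $S$-class number is prime to $p$, they vanish. Choose cochains $c_{ij}$ with $dc_{ij}=a_i\cup b_j$.

\emph{Step 1: commutators.} Let $\mathcal K\subset G_S$ be the kernel of $(\rho,\hl,\Psi)$. The $a_i$ and $b_j$ restrict to homomorphisms on $\mathcal K$. They vanish on $[\mathcal K,\mathcal K]$, where $c_{ij}$ is additive and is given by
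\begin{equation}\label{comm}c_{ij}([x,y])=\langle a_i(y),b_j(x)\rangle-\langle a_i(x),b_j(y)\rangle.\end{equation}
The $a_i$ are linearly independent in $H^1(G_S,M_A)\ot K$, by Lemma \ref{complex}(3). They remain so on $\mathcal K$, because $g_0$ is central in $G_S/\mathcal K$ and acts by $-1$.

The modules $M_A\ot K$ and $M_A^c\ot K$ are absolutely irreducible. They are not isomorphic. Indeed, by Lemma \ref{local}(3) and $d\ge2$, the elements $\hl\Psi(\gamma)^2-1$ with $\rho(\gamma)=1$ do not all lie in $P$. Hence the image of $\mathcal K$ under the $a_i$ and $b_j$ spans $(M_A^h\oplus(M_A^c)^h)\ot K$.

By \eqref{comm}, the matrices $c(z)=(c_{ij}(z))$ for $z\in[\mathcal K,\mathcal K]$ span all matrices of size $h$. Choose $z_1=1,z_2,\dots,z_s$ in $[\mathcal K,\mathcal K]$ such that the $c(z_k)-{}^tc(z_k)$ span the alternating matrices.

\emph{Step 2: the primes.} Fix a generator of $\Z_p(1)$. For each $n$ and $k$, choose a new prime $w$ of $E$, of degree one and not above $S$, whose Frobenius is $g_0z_k$ in a large finite quotient of $G_S$. We take this quotient large enough to determine all the above cochains, their conjugates, and the Galois modules, modulo $\fm_A^n$. We also require it to determine the action on $E(\mu_{p^n},(\cO_{E,S}^\times)^{1/p^n})$.

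Both $g_0$ and $z_k$ act trivially on this field, so $w$ splits completely in it. By class field theory, the $p^n$-th power residue symbol at $w$ extends to a character $\eta:G_E\to\Z/p^n$ that is unramified outside $w$ and trivial at the places above $S$. Put $\eta_v=\eta-\eta^c$. These primes and characters form an auxiliary set $Q_n$.

\emph{Step 3: the derivatives.} We work modulo $\fm_A^n$. The derivative $\partial\bM_n/\partial T_k$ induces the Bockstein map of the deformation by $\eta_v$. Since $\eta_v$ is trivial at $S$, this map sends the class of $a_i$ to the class of $\pm\eta_v\cup a_i$, with zero local components. Its pairing with $b_j$ is linear in $\eta_v$, so we treat $\eta$ and $\eta^c$ separately.

The global cochain $\eta\cup a_i\cup b_j$ is the coboundary of $-\eta\cup c_{ij}$. So the pairing for $\eta$ is a sum of local invariants, as for the height pairings of \cite{MT} and \cite[Ch.~11]{N1}. The terms at $S$ vanish, because $\eta$ is trivial there. At a place above $Q_n$ we have $b_j=dy_j$ locally, and the term is the invariant of $\eta\cup u_{ij}$. Here $u_{ij}$ is the unramified cocycle $c_{ij}+a_i\cup y_j$.

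This invariant vanishes except at $w$, where it equals $\pm u_{ij}(\Frob_w)$ with a universal sign. At $w$ we have $y_j=-b_j(g_0)/2$. Hence $u_{ij}(\Frob_w)$ is $c_{ij}(z_k)$ plus a constant independent of $k$ and $n$.

To treat $\eta^c$, conjugate by $c$. This replaces $(a_i,b_j)$ by $(b_i,a_j)$. The Weil pairing is alternating, so by \eqref{comm} it replaces $c_{ij}(z_k)$ by $c_{ji}(z_k)$.

Passing to the limit, the matrix of $\beta_k$ with respect to the $a_i$ and the forms $b_j$ is
\[\pm\big(c(z_k)-{}^tc(z_k)\big)+(\text{a matrix independent of }k).\]
So the differences $\beta_k-\beta_1$ span the alternating matrices. As $h$ is even, some of these are invertible, and the forms $b_j$ are therefore a basis of the dual of the cokernel.
\end{proof}

Fix the $Q_n$ as in the lemma. Put $\mathfrak X=\operatorname{coker}\bM_\infty$ and $\mathfrak P=(P,T_1,\dots,T_s)\subset R$.

\begin{lm}\label{divide} Let $y\in R$. Suppose that $\fe'y\in(\Ann_R\mathfrak X)^2$ for some non-zero $\fe'\in\Lambda$. Then $D$ divides $y|_{T=0}$ in $\Lambda_P$.\end{lm}
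\begin{proof}
Over the regular local ring $R_{\mathfrak P}$, the matrix $\bM_\infty$ is equivalent to the direct sum of an identity matrix and a matrix $\bM'$ of size $h$ with entries in $\mathfrak P$. The ring $R_{\mathfrak P}/P$ is regular, with graded ring $K[T_1,\dots,T_s]$. There $\bM'$ has linear part $\sum_kT_k\beta_k$.

Since $h$ is even, Lemma \ref{bock} shows that $\det\sum_kT_k\beta_k\ne0$. So $\det\bM'\notin PR_{\mathfrak P}$. In $R_{\mathfrak P}$, the element $\fe'$ is a unit times a power of a generator of $P$. Hence no prime factor $\mathfrak r$ of $\det\bM'$ divides $\fe'$.

We claim that $\mathfrak X_{\mathfrak r}$ is generated by two elements. Otherwise $h\geq4$, and $\mathfrak r$ divides all minors of $\bM'$ of size $h-2$. The initial form of $\mathfrak r$ modulo $P$ is then a non-constant form dividing the corresponding minors of $\sum_kT_k\beta_k$. By Lemma \ref{bock}, the alternating matrices of rank less than $h-2$ would then have codimension at most one among all alternating matrices. But this codimension is six. This proves the claim.

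Let $\fa$ be the annihilator of $\mathfrak X$. We conclude that
\[\operatorname{ord}_{\mathfrak r}\det\bM_\infty=\operatorname{length}\mathfrak X_{\mathfrak r}\le2\operatorname{ord}_{\mathfrak r}\fa\le\operatorname{ord}_{\mathfrak r}y.\]
So $\det\bM_\infty$ divides $y$ in $R_{\mathfrak P}$. Now set $T=0$.
\end{proof}

\subsection{The divisibility}
We need a theorem of Fresnel and de Mathan \cite{FM}; see also \cite[Thm.~4.7]{Op}. It states that, for any $C_0>1$, every continuous function $\varphi:\Z_p\to\C_p$ has an expansion
\[\varphi(x)=\sum_{\zeta\in\mu_{p^\infty}}b_\zeta\zeta^x,\qquad b_\zeta\to0,\quad\sup_\zeta|b_\zeta|\le C_0\sup_x|\varphi(x)|.\]

\begin{thm}\label{main} We have $\cL\in D\,\Lambda_\OO[1/p]$. If \eqref{loc} holds, then $\cL\in D\,\Lambda_\OO$.\end{thm}
\begin{proof}
Fix a good prime $P$, a functional $t$, and $u\in\OO$ with $0<|u|<1$. Lift $p^m\cL_{Q_n}$ to $F_n\in R_\OO$, and put
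\[x=\lim t(uF_n)\in R.\]
By Theorem \ref{analytic}(2), we have $x|_{T=0}=p^mt(u\cL)$.

We first show that $\fe x\in(\Ann\mathfrak X)^2$. Let $\fa_n\subset R$ be the preimage of $\fa_{Q_n}$, and let $\fa_\infty$ be the ideal of limits of sequences $x_n\in\fa_n$. In $R_{Q_n}$, such an $x_n$ times the identity matrix is a multiple of $\bM_n$. Taking limits shows that $\fa_\infty$ kills $\mathfrak X$.

For each $j$, we have $\fa_n+\fm_R^j=\fa_\infty+\fm_R^j$ for all $n$ in a set of the ultrafilter. The kernel of $R\to R_{Q_n}$ tends to zero. So \eqref{square} gives $\fe x\in\fa_\infty^2+\fm_R^j$ for all $j$. Hence $\fe x\in\fa_\infty^2$.

Next we show that $x\in p^mR$. View $R_\OO$ as the ring of measures on $\Z_p^{d+s}$. A given coefficient of a power series is then the integral of a product of binomial polynomials. By the theorem of Fresnel and de Mathan, this product is congruent modulo $p^m$ to a finite linear combination of characters of finite order, with coefficients of absolute value at most $|u|^{-1}$.

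For large $n$ these characters factor through $\Gamma_{Q_n}$. By Theorem \ref{analytic}(3), the values of $F_n$ at them lie in $p^m\OO$. So the given coefficient of $uF_n$ lies in $p^m\OO$ for large $n$. This proves that $x\in p^mR$.

Lemma \ref{divide}, applied to $y=x/p^m$ and $\fe'=p^m\fe$, now shows that $D$ divides $t(u\cL)$ in $\Lambda_P$. This holds for every good $P$ and every $t$. By \eqref{fun}, $u\cL$ is divisible in $\Lambda_\OO$ by the prime-to-$p$ part of $D$. This is the first assertion.

If \eqref{loc} holds, every $P$ is good, so $u\cL\in D\Lambda_\OO$. The coefficients of $\cL/D$ then have absolute value at most $|u|^{-1}$. Letting $|u|$ tend to $1$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}] Combine Theorem \ref{main} with Lemma \ref{complex}(2).\end{proof}

\begin{proof}[Proof of Theorem \ref{B}] By Hypothesis A, the restriction of $\rho$ to $G_E$ is residually absolutely irreducible. Under the stated assumptions, \cite[Thm.~B]{Hs} then asserts that $\cL$ has $\mu$-invariant zero. In particular $\cL\ne0$. Both claims follow from Theorem \ref{A}.\end{proof}

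\begin{proof}[Proof of Theorem \ref{C}]
We may assume that $\cL\ne0$. At the character $z=\hl^{-1}$, the module $M$ specializes to $V_p\mathcal E$ after inverting $p$ and extending scalars. The groups $H^1(E_w,V_p\mathcal E)$ vanish for $w\nmid p$. So the kernel of $\bM(z)$ surjects onto the space of global classes that vanish at $\Sb_p$.

The space $\bigoplus_{w\in\Sb_p}H^1_f(E_w,V_p\mathcal E)$ has dimension $d$. Hence the kernel of $\bM(z)$ has dimension at least $\operatorname{corank}\Sel_{p^\infty}(\mathcal E/E)-d$. The determinant $D$ vanishes at $z$ to at least this order. By Theorem \ref{main}, so does $\cL$.
\end{proof}

\begin{thebibliography}{CLW}
\bibitem[BK]{BK} K. Bannai and S. Kobayashi, \emph{Algebraic theta functions and the $p$-adic interpolation of Eisenstein--Kronecker numbers}, Duke Math. J. 153 (2010).
\bibitem[BD]{BD} M. Bertolini and H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
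\bibitem[BDP]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
\bibitem[Bl]{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.
\bibitem[BZ]{BZ} J.-F. Boutot and T. Zink, \emph{On the $p$-adic uniformization of quaternionic Shimura curves}, preprint.
\bibitem[BCS]{BCS} A. Burungale, F. Castella and C. Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, Int. Math. Res. Not. (2025).
\bibitem[Ca1]{Ca1} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[Ca2]{Ca2} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[CD]{CD} F. Castella and K. T. Do, \emph{Diagonal cycles and anticyclotomic Iwasawa theory of modular forms}, arXiv:2303.06751.
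\bibitem[CH]{CH} F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).
\bibitem[CLW]{CLW} F. Castella, Z. Liu and X. Wan, \emph{Iwasawa--Greenberg main conjecture for non-ordinary modular forms and Eisenstein congruences on $\mathrm{GU}(3,1)$}, arXiv:2109.08375.
\bibitem[Fi]{Fi} T. Finis, \emph{Divisibility of anticyclotomic $L$-functions and theta functions with complex multiplication}, Ann. of Math. 163 (2006).
\bibitem[Fo]{Fo} O. Fouquet, \emph{Dihedral Iwasawa theory of nearly ordinary quaternionic automorphic forms}, Compos. Math. 149 (2013).
\bibitem[FM]{FM} J. Fresnel and B. de Mathan, \emph{Alg\`ebres $L^1$ $p$-adiques}, Bull. Soc. Math. France 106 (1978).
\bibitem[GJ]{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.
\bibitem[Ha]{Ha} M. Harris, \emph{$L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms}, J. Amer. Math. Soc. 6 (1993).
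\bibitem[HKS]{HKS} M. Harris, S. Kudla and W. Sweet, \emph{Theta dichotomy for unitary groups}, J. Amer. Math. Soc. 9 (1996).
\bibitem[Ho]{Ho} B. Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).
\bibitem[Hs]{Hs} M.-L. Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. 19 (2014).
\bibitem[Ic]{Ic} A. Ichino, \emph{A regularized Siegel--Weil formula for unitary groups}, Math. Z. 247 (2004).
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KN]{KN} D. Kriz and A. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem[KS]{KS} S. Kudla and W. Sweet, \emph{Degenerate principal series representations for $\mathrm U(n,n)$}, Israel J. Math. 98 (1997).
\bibitem[LL]{LL} J.-P. Labesse and R. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).
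\bibitem[Le]{Le} Y.-S. Lee, \emph{Hida family of theta lift from $\mathrm U(1)$ to definite $\mathrm U(2)$}, arXiv:2406.12351.
\bibitem[Li1]{Li1} Y. Liu, \emph{Arithmetic theta lifting and $L$-derivatives for unitary groups, I}, Algebra Number Theory 5 (2011).
\bibitem[Li2]{Li2} Y. Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, Camb. J. Math. 9 (2021).
\bibitem[LZZ]{LZZ} Y. Liu, S. Zhang and W. Zhang, \emph{A $p$-adic Waldspurger formula}, Duke Math. J. 167 (2018).
\bibitem[Lo]{Lo} M. Longo, \emph{Anticyclotomic Iwasawa's main conjecture for Hilbert modular forms}, Comment. Math. Helv. 87 (2012).
\bibitem[LPV]{LPV} M. Longo, M. R. Pati and S. Vigni, \emph{Anticyclotomic Iwasawa main conjectures for modular forms}, arXiv:2603.22483.
\bibitem[MT]{MT} B. Mazur and J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
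\bibitem[Mu]{Mu} D. Mumford, \emph{Tata lectures on theta III}, Birkh\"auser, 1991.
\bibitem[N1]{N1} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[N2]{N2} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).
\bibitem[NN]{NN} J. Nekov\'a\v r and W. Nizio\l, \emph{Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields}, Algebra Number Theory 10 (2016).
\bibitem[Op]{Op} A. Ophir, \emph{On the rigidity of invariant norms on the $p$-adic Schr\"odinger representation}, arXiv:2101.00342.
\bibitem[Sw]{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
\bibitem[Te]{Te} J. Teitelbaum, \emph{Geometry of an \'etale covering of the $p$-adic upper half plane}, Ann. Inst. Fourier 40 (1990).
\bibitem[VO]{VO} J. Van Order, \emph{On the dihedral main conjectures of Iwasawa theory for Hilbert modular eigenforms}, arXiv:1112.3823.
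\bibitem[Va]{Va} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).
\bibitem[Wan]{Wan} X. Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma 3 (2015).
\bibitem[Wn1]{Wn1} Haining Wang, \emph{On the anticyclotomic Iwasawa main conjecture for Hilbert modular forms of parallel weights}, arXiv:1909.12374.
\bibitem[Wn2]{Wn2} Haining Wang, \emph{Arithmetic level raising on triple product of Shimura curves and Gross--Kudla--Schoen diagonal cycles I}, preprint, 2020.
\bibitem[Wr]{Wr} Haoran Wang, \emph{L'espace sym\'etrique de Drinfeld et correspondance de Langlands locale I}, Math. Z. 278 (2014); arXiv:1401.0530.
\bibitem[Ya]{Ya} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
\end{thebibliography}
\end{document}
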